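# Deift's problem for smooth data: KdV solutions are global and almost periodic in space, but generically not in time

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider the Korteweg–de Vries equation
$$q_t=-q_{xxx}+6qq_x,\qquad q(0,\cdot)=q_0. \tag{KdV}$$
Deift [De] conjectured that almost periodic data produce global solutions that are almost periodic in space and time. Motivated by this, Damanik and Lenz [DL] showed that a generic continuous quasi-periodic potential has no absolutely continuous spectrum. Thus the known *methods* for proving the conjecture fail generically. This paper determines what happens to the conjecture itself.

### Previous results

- Almost periodicity in time is known for periodic data (McKean–Trubowitz), certain limit-periodic data (Egorova), and classes of reflectionless data with absolutely continuous spectrum [BDGL, EVY]. These include small analytic quasi-periodic data with Diophantine frequencies, for which Damanik and Goldstein proved global existence.
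- For large quasi-periodic data, Tsugawa proved local well-posedness. Kotani [Ko] constructed global solutions for smooth almost periodic data, but without showing that they stay bounded or almost periodic in $x$.
- Chapouto, Killip and Vişan [CKV] proved that bounded solutions are unique. They also disproved the conjecture with a rough continuous datum whose solution becomes discontinuous.
- Damanik, Lukić, Volberg and Yuditskii [DLVY] proposed a program for constructing a counterexample among reflectionless potentials.

To my knowledge, both halves of the conjecture have remained open for smooth data. I have not been able to search the literature, so attributions are from memory.

### New results

A *solution* is a real continuous function on $\mathbb R^2$ that is bounded on each strip $|t|\le T$ and satisfies (KdV) in distributions. We write $C^s$ for the Hölder space of bounded functions on $\mathbb R$, and $C_b^\infty$ for the functions whose derivatives of every order $k\ge0$ are bounded. Almost periodicity is meant in Bohr's sense.

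The first theorem proves the existence and spatial parts of the conjecture, with no smallness, arithmetic or spectral hypothesis.

**Theorem A.** *Let $3/2<s<2$. Every real $q_0\in C^s$ has a unique global solution $q$. Moreover:*

1. *$\|q(t)\|_\infty\le C_s(1+\|q_0\|_{C^s})^4(1+|t|)^2$.*
2. *If data are bounded in $C^s$ and converge locally uniformly, then their solutions converge locally uniformly on $\mathbb R^2$ to the solution with the limiting datum.*
3. *If $q_0$ is almost periodic, then so is every $q(t)$, with frequency module contained in that of $q_0$.*
4. *If $q_0\in C_b^\infty$, then $q$ is smooth, and all its derivatives are bounded on each strip $|t|\le T$.*

*The exponent $3/2$ cannot be lowered: for $s<3/2$, $\|q(1)\|_\infty$ is unbounded on some $C^s$-bounded set of Schwartz data.*

The temporal part is generically false, for every aperiodic frequency module. Let $\Gamma$ be a dense subgroup of $\mathbb R$, and let $\mathcal T_\Gamma$ be the real trigonometric polynomials with frequencies in $\Gamma$. Call a Fréchet space $E\hookrightarrow C_b(\mathbb R)$ *admissible* if $\mathcal T_\Gamma$ is a dense subspace of $E$ and
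$$\{\cos\mu x,\ \sin \mu x:\ \mu\in\Gamma,\ |\mu|\le1\}$$
is bounded in $E$. Examples are the closures of $\mathcal T_\Gamma$ in $C_b^k$, in $C_b^\infty$, and in the bounded holomorphic functions on a strip. Another is the space $C(\mathbb T^d)$, $d\geq 2$, of [DL], sampled along any minimal translation flow.

**Theorem B.** *Let $E$ be admissible.*

1. *If $E\hookrightarrow C^s$ for some $s>3/2$, then for a residual set of $q_0\in E$ the function $t\mapsto q(t,0)$ is not almost periodic.*
2. *In general, a residual set of $q_0\in E$ admits no solution that is bounded on $\mathbb R^2$ and has $q(\cdot,0)$ almost periodic. In particular, Deift's conjecture fails generically in the setting of [DL].*

The conjecture fails even for two cosines. Let $\gamma(a)$ be the length of the first spectral gap of $-\partial_x^2+a\cos x$. It is positive for $a\neq0$.

**Theorem C.** *For almost every $(a,b)$ with $2|b|<\gamma(a)$, there is a dense $G_\delta$ set of $\beta>0$ for which the global smooth solution with*
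$$q_0(x)=a\cos x+b\cos\beta x$$
*has an orbit $\{q(t):t\ge0\}$ that is not precompact in $C_b(\mathbb R)$. In particular, $q$ is not almost periodic on $\mathbb R^2$.*

Since $a,b$ may be arbitrarily small, the Diophantine hypothesis in [BDGL] cannot be dropped. For a specific large Diophantine datum such as $\cos x+\cos\sqrt2x$, Theorem A gives a global smooth solution that is quasi-periodic in space. I do not decide its almost periodicity in time.

### Results used

We use the classical global solvability of KdV in Schwartz space and its polynomial conservation laws. We also use Bourgain's $L^2$ theory (only for sharpness), the periodic theory stated in Section 5, and the following theorem.

**Uniqueness [CKV].** *Two distributional solutions in $L^\infty((-T,T)\times\mathbb R)$ that are weak-$*$ continuous in $t$ and agree at $t=0$ coincide.*

Section 2 builds on the Gardner transform (Miura–Gardner–Kruskal). Isolating frequencies by a one-parameter family of conservation laws is an idea of Killip–Vişan–Zhang and Koch–Tataru. Dodson–Soffer–Spencer used localized conservation laws for lattice NLS with bounded data.

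## 2. The a priori estimate

Fix $s\in(3/2,2)$. Implicit constants in this section depend only on $s$.

**Proposition 1.** *There is $c_*\in(0,1)$ with the following property. Let $q$ be a Schwartz solution, $T\ge1$, and $\varepsilon=\|q(0)\|_{C^s}$. If $\varepsilon^2T\le c_*$, then*
$$\|q(t)\|_\infty\le\tfrac1{100},\qquad \|q(t)\|_{C^{s-3/2}}\lesssim\varepsilon\sqrt T\qquad(|t|\le T).$$

The time $\varepsilon^{-2}$ exceeds the scaling time $\varepsilon^{-3/2}$, and this will give global existence. The idea of the proof is to average frequency $N$ over the distance, of order $TN^2$, that it can travel.

### Step 1. Norms

For $R\ge1$ put
$$\phi_{R,y}(x)=R^{-1}\operatorname{sech}\frac{x-y}R,\qquad \|f\|_R^2=\sup_y\int |f|^2\phi_{R,y}.$$
This norm is translation invariant, so convolution with a finite measure has operator norm at most its total variation. Also $\|f\|_R\lesssim\|f\|_\infty$, and
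$$\|f\|_R\lesssim\max(1,R'/R)^{1/2}\|f\|_{R'}. \tag{1}$$
Indeed, $\phi_{R,y}\le (R'/R)\phi_{R',y}$ if $R\le R'$, and $\phi_{R,y}\lesssim\phi_{R,y}*\phi_{R',0}$ if $R\ge R'$.

Let $P_N$, $N=1,2,4,\dots$, be smooth Littlewood–Paley projections, with $P_1$ covering the low frequencies. For a parameter $\Lambda\ge8$ define
$$X=X(t)=\sup_N N^s\|P_Nq(t)\|_{\Lambda N^2}.$$
Then
$$X\lesssim\|q\|_{C^s},\qquad \|q\|_{C^{s-3/2}}\lesssim\Lambda^{1/2}X. \tag{2}$$
The second bound follows from $\|P_Nq\|_\infty\lesssim(NR)^{1/2}\|P_Nq\|_R$. To obtain this, write $P_Nq=Nk(N\cdot)*P_Nq$ with $k$ Schwartz and apply Cauchy–Schwarz on unit intervals.

Now fix $N$, put $R=\Lambda N^2$, and let $h\in\{\pm1/N,\pm2/N,\pm3/N\}$. Define
$$S_hf=(1+h\partial)^{-1}f=\int_0^\infty e^{-u}f(\cdot-hu)\,du,\qquad w=w_h=S_hq,$$
$$B=N^{-2}\partial^2S_{1/N}S_{2/N}S_{3/N},\qquad \widetilde B=N^{-1}\partial B.$$
By (1),
$$\|P_Mq\|_R\lesssim XM^{-s}\max(1,M/N).$$
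On the range of $P_M$, the operator $\partial S_h=(1-S_h)/h$ has norm $O(\min(M,N))$. Hence $B$ and $\widetilde B$ have norm $O(\min(M/N,1)^2)$ there. Summing over $M$ and using $1<s<2$ gives
$$\|q\|_R+\|w\|_R+\|w'\|_R\lesssim X,\qquad \|Bq\|_R+\|\widetilde Bq\|_R\lesssim N^{-s}X. \tag{3}$$
Dividing by the symbols of $B$ and $S_1$ gives the converse bounds
$$\|P_Nq\|_R\lesssim\|Bq\|_R\quad(N\ge2),\qquad \|P_1q\|_\Lambda\lesssim\|S_1q\|_\Lambda. \tag{4}$$

### Step 2. Conservation laws

Work on a time interval where $\|q\|_\infty\le\delta\le1/100$. By contraction, the equation
$$v=w-h^2S_h(v^2),\qquad\text{equivalently}\qquad q=v+hv'+h^2v^2,$$
has a unique solution $v=v_h$ with $\|v\|_\infty\le2\delta$. By the implicit function theorem and the differential equation, $v$ is smooth in $(t,x)$, with derivatives bounded in $x$. The fixed point equation, its $x$-derivative and (3) give
$$\|v\|_R+\|v'\|_R\lesssim X,\qquad \|v-w\|_R+\|v'-w'\|_R\lesssim N^{-2}\delta X. \tag{5}$$

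Gardner's identity is
$$q_t+q_{xxx}-6qq_x=(1+h\partial+2h^2v)\big(v_t+v_{xxx}-6(v+h^2v^2)v_x\big).$$
The operator on the right is injective on bounded functions, because $\|2h^2v\|_\infty<1$. Hence
$$v_t=-v_{xxx}+6(v+h^2v^2)v_x. \tag{6}$$
For $\phi=\phi_{R,y}$ it follows that
$$\frac d{dt}\int v_h^2\phi=\int v_h^2\phi'''-\int j_h\phi',\qquad j_h=3(v_h')^2+4v_h^3+3h^2v_h^4. \tag{7}$$

### Step 3. The nonlinear terms

Write $\langle f\rangle=\int f\chi$, where $\chi$ is either $\phi$ or $R\phi'$. Since $|\phi^{(k)}|\lesssim R^{-k}\phi$ for $k\le3$,
$$|\langle fg\rangle|+R\,|\langle(fg)'\rangle|\lesssim\|f\|_R\|g\|_R.$$
Put $z=S_h(w^2)$, so that $\|z\|_R+\|z'\|_R\lesssim\delta X$. From $q=w+hw'$ and $w^2=z+hz'$ we get the identities
$$q^3=w^3+h(w^3)'+h^2(w')^2(2w+q),$$
$$wz=w^3+h\left(\tfrac13w^3-wz\right)'-h^2w'z'.$$
Together with (3), (5) and $R^{-1}\le N^{-2}$, these show that $\langle w^3\rangle$, $\langle wz\rangle$ and $\langle v^3\rangle$ each equal $\langle q^3\rangle+O(N^{-2}\delta X^2)$.

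Also,
$$v-w=-h^2z+h^2S_h(w^2-v^2),$$
and the last term has $\|\cdot\|_R$-norm $O(N^{-4}\delta^2X)$. Expanding $v^2=w^2+2w(v-w)+(v-w)^2$ and using (5), we obtain
$$\langle v_h^2\rangle=\langle w_h^2\rangle-2h^2\langle q^3\rangle+O(N^{-4}\delta X^2), \tag{8}$$
$$\langle j_h\rangle=3\langle (w_h')^2\rangle+4\langle q^3\rangle+O(N^{-2}X^2). \tag{9}$$

### Step 4. Cancellation

Let $G_h=\frac12(S_h+S_{-h})=(1-h^2\partial^2)^{-1}$. Since $w^2=qw-\frac h2(w^2)'$ and $hw'=q-w$,
$$\begin{aligned}
\tfrac12(w_h^2+w_{-h}^2)&=q\,G_hq+r_h,\\
\tfrac12\big((w_h')^2+(w_{-h}')^2\big)&=-q\,\partial^2G_hq+h^{-2}r_h,
\end{aligned} \tag{10}$$
where $r_h=-\frac h4(w_h^2-w_{-h}^2)'$. By (3), $\|w_h-w_{-h}\|_R\lesssim|h|X$. Therefore
$$\langle r_h\rangle=O(h^2R^{-1}X^2).$$

Take $(c_1,c_2,c_3)=(\frac1{24},-\frac1{15},\frac1{40})$. Then
$$\sum c_k=\sum k^2c_k=0,\qquad \sum_{k=1}^3\frac{c_k}{1+k^2\xi^2}=\frac{\xi^4}{\prod_{k=1}^3(1+k^2\xi^2)}.$$
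In particular $\sum c_kG_{k/N}=B^*B$. Define
$$D=\sum_{k=1}^3\frac{c_k}2\big(v_{k/N}^2+v_{-k/N}^2\big),\qquad J=\sum_{k=1}^3\frac{c_k}2\big(j_{k/N}+j_{-k/N}\big).$$
The terms $\langle q^3\rangle$ in (8) and (9) cancel in these sums, and (10) yields
$$\langle D\rangle=\langle q\,B^*Bq\rangle+O\big((\delta+\Lambda^{-1})N^{-4}X^2\big),$$
$$\langle J\rangle=3N^2\langle q\,\widetilde B^*\widetilde Bq\rangle+O(N^{-2}X^2).$$

Each of $B,\widetilde B$ is convolution with the $1/N$-dilate of a fixed finite measure $\mu$ satisfying $\int e^{|u|/4}d|\mu|<\infty$. Moreover,
$$|\chi(x-u)-\chi(x)|\lesssim R^{-1}|u|e^{|u|/R}\phi(x).$$
Thus $|[B,\chi]q|\lesssim(NR)^{-1}\phi\cdot(\nu*|q|)$ for a positive measure $\nu$ of mass $O(1)$. Consequently
$$\langle q\,B^*Bq\rangle=\langle(Bq)^2\rangle+O\big((NR)^{-1}\|q\|_R\|Bq\|_R\big),$$
and likewise for $\widetilde B$. Using (3) and $s<2$, we conclude that
$$\int D\phi=\int(Bq)^2\phi+O\big((\delta+\Lambda^{-1})N^{-2s}X^2\big) \tag{11}$$
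and $|\langle J\rangle|\lesssim N^{2-2s}X^2$. By (7),
$$\Big|\frac d{dt}\int D\phi\Big|\lesssim \big(R^{-3}+R^{-1}N^{2-2s}\big)X^2\lesssim\Lambda^{-1}N^{-2s}X^2. \tag{12}$$

For $N=1$ we use $v_1^2$ in place of $D$. Directly from (5) and (7),
$$\int v_1^2\phi=\int (S_1q)^2\phi+O(\delta X^2),\qquad \Big|\frac d{dt}\int v_1^2\phi\Big|\lesssim\Lambda^{-1}X^2. \tag{13}$$

### Step 5. Closing the estimate

Suppose $\|q(t)\|_\infty\le\delta$ on $[0,t_1]$, where $t_1\le T$. Let $X_*=\sup_{[0,t_1]}X$, which is finite by (2). Integrate (12) and (13), apply (3), (4) and (11), and take suprema over $y$ and $N$. This gives
$$X_*^2\le C\varepsilon^2+C(\delta+T/\Lambda)X_*^2.$$
Fix $\delta$ small, and take $\Lambda=AT$ with $A\ge8$ a large constant, so that the last term can be absorbed. Then (2) gives
$$\|q(t)\|_{C^{s-3/2}}\lesssim\varepsilon\sqrt T\qquad\text{on }[0,t_1].$$
If $c_*$ is small enough, this implies $\|q(t)\|_\infty\le\delta/2$ there, a bound that also holds initially. By continuity we may take $t_1=T$. Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$. ∎

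## 3. Proof of Theorem A

**Existence and parts 1–2.** Let $q$ be a Schwartz solution with $\|q_0\|_{C^s}\le M$, where $M\geq1$, and let $T\ge1$. Put
$$q^\lambda(t,x)=\lambda^2q(\lambda^3t,\lambda x),\qquad \lambda=\frac{c_*}{M^2T}.$$
This is a solution whose datum has norm at most $\lambda^2M$, and
$$(\lambda^2M)^2\cdot T\lambda^{-3}=c_*.$$
Proposition 1 therefore applies up to time $T\lambda^{-3}$. Scaling back, for $|t|\le T$,
$$\|q(t)\|_\infty\le\lambda^{-2}\lesssim M^4T^2,\qquad \|q(t)\|_{C^{s-3/2}}\le C(M,T). \tag{14}$$

These bounds also give equicontinuity in time. Indeed, mollifying in $x$ at scale $\rho\le1$ changes $q$ by $O(\rho^{s-3/2})$, and by (KdV) the mollified function has time derivative $O(\rho^{-3})$.

Given $q_0\in C^s$, approximate it locally uniformly by $C_c^\infty$ data of norm $O(\|q_0\|_{C^s})$. Arzelà–Ascoli produces a global solution satisfying (14), and it is unique by [CKV]. The same compactness and uniqueness prove part 2.

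**Part 3.** Write $q_0(x)=f(\iota(x))$, where $G$ is the compact hull group, $\iota:\mathbb R\to G$ is the natural homomorphism with dense range, and $f\in C(G)$. The data $f(\theta+\iota(\cdot))$ are bounded in $C^s$ and depend continuously on $\theta$ in the uniform norm.

Let $F(t,\theta)$ be the value at $(t,0)$ of the corresponding solution. By part 2, $F$ is continuous. By uniqueness, $q(t,x)=F(t,\iota(x))$. This proves part 3.

**Part 4.** Fix $T$, and fix $\zeta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For dyadic $L\ge1$, let $q_L$ be the solution with datum $\zeta(x/L)q_0$. After first rescaling $q_0$ and $T$ as above, we may assume that $|q_L|\le1/100$ for $|t|\le T$ and all $L$. Constants may now depend on $T$ and the $C_b^k$ norms of $q_0$, but not on $L$.

The $k$th polynomial conserved quantity is $\int(\partial^kq)^2$ plus integrals of monomials of degree $p\ge3$ containing $2m$ derivatives, where $m=k+2-p\le k-1$. After integration by parts, no factor carries more than $m$ derivatives. By Gagliardo–Nirenberg, each such integral is $O(\|q\|_\infty^{p-2}\|\partial^mq\|_{L^2}^2)$. Induction on $k$ gives
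$$\|q_L(t)\|_{H^k}\le C_kL^{1/2}.$$

Let $u_L$ be the Gardner variable of $q_L$ with $h=1$. The fixed point equation and the identity $u_L'=q_L-u_L-u_L^2$ give
$$\|u_L\|_{W^{1,\infty}}\le C,\qquad \|u_L\|_{H^k}\le C_kL^{1/2}.$$
By (6), the difference $d=u_{2L}-u_L$ satisfies $d_t=-d_{xxx}+(gd)_x$ with $\|g\|_{W^{1,\infty}}\le C$. Hence $e=\zeta(4x/L)d$ satisfies
$$e_t=-e_{xxx}+(ge)_x+H,\qquad \|H\|_{L^2}\le CL^{-1}\|d\|_{H^2}\le CL^{-1/2}.$$

At $t=0$ we have $d'+(1+u_L+u_{2L})d=0$ on $[-L,L]$. Thus $|d(0,x)|\le \exp(-L/4)$ for $|x|\le L/2$. The $L^2$ energy estimate now gives $\|e(t)\|_{L^2}\le CL^{-1/2}$, and so
$$\|e\|_{H^k}\le\|e\|_{L^2}^{3/4}\|e\|_{H^{4k}}^{1/4}\le C_kL^{-1/4}.$$
This is summable over dyadic $L$. All $x$-derivatives of $u_L$, and therefore of $q_L$, are thus bounded on $|x|\le1/4$, uniformly in $L$. By part 2 the same holds for $q$. The constants are unchanged if $q_0$ is translated, and time derivatives are controlled by the equation.

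**Sharpness.** It suffices to treat $1<s<3/2$. Take a real Schwartz function $g\ne0$ with Fourier support in $1\le|\xi|\le2$, and set
$$q_0=N^{3/2-s}e^{\partial^3}[g(N\cdot)].$$
Van der Corput's lemma gives $\|q_0\|_\infty\lesssim N^{-s}$, so $\|q_0\|_{C^s}\lesssim1$. Also $\|q_0\|_{L^2}\lesssim N^{1-s}\to0$.

For small $L^2$ data, Bourgain's contraction argument [Bo] gives $\|q(1)-e^{-\partial^3}q_0\|_{L^2}\lesssim\|q_0\|_{L^2}^2$. Therefore
$$\int q(1,x)\,Ng(Nx)\,dx=N^{3/2-s}\big(\|g\|_{L^2}^2+O(N^{1-s})\big)\to\infty.$$
Hence $\|q(1)\|_\infty\to\infty$. ∎

## 4. Proof of Theorem B

The mechanism is Galilean invariance: if $q$ has datum $f$, then $q(t,x+6ct)+c$ has datum $f+c$. A very long wave looks like different constants in different places, so it should shift temporal frequencies by different amounts. We show that almost periodicity on a nonmeager set of data forbids this.

### Two facts about bounded solutions

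For $K\in C_c^\infty(\mathbb R;\mathbb C)$ and $|c|\le1$, set
$$Z_K(t,x,c)=\int K(\tau)\,q(t+\tau,x+6c\tau)\,d\tau.$$

**Lemma 2.** *There is $\rho=\rho(K)$ such that, if a solution satisfies $|q|\le m$ within distance $\rho$ of $(t,x_0)$, then $Z_K(t,\cdot,c)$ is Lipschitz on $[x_0-1,x_0+1]$ with constant $C(K,m)$.*

*Proof.* The equation gives, in distributions,
$$\partial_x^3Z_K=Z_{K'}+\partial_x\Big(6cZ_K+3\int K(\tau)\,q^2(t+\tau,x+6c\tau)\,d\tau\Big). \tag{15}$$
So on this interval $Z_K$ is a function of controlled $W^{2,\infty}$ norm plus a quadratic polynomial. The bound on $Z_K$ itself controls the polynomial. ∎

**Lemma 3.** *Let $q_j$ be solutions with $|q_j|\le m$ on $\mathbb R^2$ and $q_j(0)\to f\in C_b^\infty$ uniformly. Let $q$ be the solution with datum $f$. Then, along a subsequence, $q_j(\cdot,0)\to q(\cdot,0)$ in distributions.*

*Proof.* For each test function $\varphi$, the functions $t\mapsto\int q_j\varphi\,dx$ are uniformly Lipschitz. Along a subsequence, therefore, $q_j(t)\rightharpoonup u(t)$ weak-$*$ for every $t$, with $u$ weak-$*$ continuous. We may also assume that $(q_j-u)^2\rightharpoonup\mu$ weak-$*$ in $L^\infty(\mathbb R^2)$. Then
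$$u_t=-u_{xxx}+3(u^2+\mu)_x.$$

Fix a test function $\varphi$ of integral $1$. Let $z_j$ be the $x$-primitive of $q_j-u$ with $\int z_j\varphi\,dx=0$. Then $z_j\to0$ in $L^2_{\rm loc}$, and the equations show that $H_j=(\partial_t+\partial_x^3)z_j$ is uniformly bounded. Kato's identity
$$(\partial_t+\partial_x^3)z_j^2-3\partial_x\big((\partial_xz_j)^2\big)=2z_jH_j$$
holds by mollification. Passing to the limit gives $\mu_x=0$.

Thus $u$ solves KdV, and $u=q$ by [CKV]. Lemma 2 upgrades the weak convergence in $x$ of $\int K(t)q_j(t,x)\,dt$ to convergence at $x=0$. ∎

### Countably many properties

Choose a countable, $L^1$-dense subset $\mathcal K$ of $\{K\in C_c^\infty(\mathbb R;\mathbb C):\int K=0\}$. Say that a solution, or its datum, has:

- property $P_0$ if $q(\cdot,0)$ is constant;
- property $P(K,n)$, where $K\in\mathcal K$ and $n\in\mathbb N$, if $|q(\cdot,0)|\le n$ and there is $\omega\in[-n,n]$ with
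$$\sup_t|Z_K(t,0,0)-e^{i\omega t}|\le\tfrac1{10}.$$

For fixed $K$ the number $\omega$ is unique. We denote it by $\omega(f)$, where $f$ is the datum. Each property persists under distributional convergence of the traces $q(\cdot,0)$. By compactness and uniqueness, the numbers $\omega$ then converge as well.

If $q(\cdot,0)$ is almost periodic, one of these properties holds. Indeed, if it is nonconstant, it has a Fourier–Bohr coefficient $A\ne0$ at some $\omega\ne0$. For a test function $\varphi$ of integral $1$, put
$$K_L(\tau)=(AL)^{-1}\varphi(\tau/L)e^{-i\omega\tau}.$$
As $L\to\infty$, we have $Z_{K_L}(t,0,0)\to e^{i\omega t}$ uniformly and $\int K_L\to0$. A small $L^1$ correction gives a suitable $K\in\mathcal K$.

**Lemma 4.** *Let $f\in C_b^\infty$ and $0<\eta\le1$. Suppose that $f+c$ has property $P(K,n)$ for all $|c|\le\eta$. Then:*

(a) *$c\mapsto\omega(f+c)$ is not constant on any neighborhood of $0$.*

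(b) *If a translate $f(\cdot+y)$ has $P(K,n)$, then $\omega(f(\cdot+y))=\omega(f)$.*

*Proof.* Let $q$ have datum $f$, and write $\Omega(c)=\omega(f+c)$. This is a continuous function of $c$. By Galilean invariance, $|q|\le n+1$ in the cone $|x|\le6\eta t$, and
$$|Z_K(t,6ct,c)-e^{i\Omega(c)t}|\le\tfrac1{10}.$$
Since $\partial_cZ_K=6\partial_xZ_{\tau K}$, Lemma 2 gives
$$|Z_K(t,x,c)-Z_K(t,x,0)|\le C|c|$$
for large $t$ and $|x|\le3\eta t$. Hence, for some small $\eta_1>0$ and all large $t$,
$$\big|Z_K(t,x,0)-e^{it\,\Omega(x/(6t))}\big|\le\tfrac15\qquad(|x|\le\eta_1t). \tag{16}$$

(a) Suppose $\Omega$ is constant near $0$, and decrease $\eta_1$ accordingly. Take a test function $\varphi\ge0$ of integral $1$, supported in $[-1,1]$, and put $\rho=\eta_1t$. By (16),
$$\Big|\int Z_K(t,x,0)\,\rho^{-1}\varphi(x/\rho)\,dx\Big|\ge\tfrac45.$$
But $K=K_1'$ with $K_1\in C_c^\infty$. Applying (15) to $K_1$ and integrating by parts shows that the integral is $O(1/\rho)$. This is a contradiction for large $t$.

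(b) Let $\omega'=\omega(f(\cdot+y))$, so that $|Z_K(t,y,0)-e^{i\omega't}|\le1/10$. By (16),
$$\big|e^{it(\Omega(y/(6t))-\omega')}-1\big|\le\tfrac3{10}$$
for all large $t$. The exponent is continuous in $t$, so it stays bounded. Dividing by $t$ and letting $t\to\infty$ gives $\Omega(0)=\omega'$. ∎

### The category argument

Fix one of the properties $P$. For part 1, let $A\subset E$ be the set of data with property $P$. For part 2, also fix $m\in\mathbb N$, and let $A$ be the set of data that have a solution with $|q|\le m$ and property $P$. It suffices to show that $A$ is nowhere dense.

Suppose that $\overline A$ contains a nonempty open set $O$. Then every $f\in O\cap\mathcal T_\Gamma$ has property $P$. This follows from Theorem A(2) for part 1, and from Lemma 3 for part 2.

If $P=P_0$, then $-f'''(0)+6f(0)f'(0)=0$ for all such $f$. Adding small constants shows that $f'(0)=0$ for all of them. Adding a small sine gives a contradiction.

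So let $P=P(K,n)$. Fix $f\in O\cap\mathcal T_\Gamma$ and a neighborhood $U$ of $0$ with $f+U+U\subset O$. By admissibility there is $\eta\in(0,1]$ such that $b\sin(\mu x+\vartheta)\in U$ whenever $|b|\le\eta$, $\mu\in\Gamma\cap[-1,1]$ and $\vartheta\in\mathbb R$. This includes the constants in $[-\eta,\eta]$.

Choose $\mu_j\in\Gamma$ with $\mu_j\downarrow0$. The almost periods of $f$ are relatively dense, so we can choose $y_j$ with
$$\mu_jy_j\to\pi/2,\qquad \|f(\cdot+y_j)-f\|_\infty\to0.$$
The translates of $f$ lie in a finite-dimensional space, so the latter convergence also holds in $E$.

Fix $|b|\le\eta$ and set $f_j=f+b\sin\mu_jx$. Then $f_j+c\in O$ for $|c|\le\eta$, and $f_j(\cdot+y_j)\in O$ for large $j$. Lemma 4(b) gives
$$\omega(f_j)=\omega(f_j(\cdot+y_j)).$$
Now $f_j\to f$ and $f_j(\cdot+y_j)\to f+b$ locally uniformly, with bounded $C_b^2$ norms. By Theorem A(2), $\omega(f)=\omega(f+b)$. This holds for every $|b|\le\eta$, contradicting Lemma 4(a). ∎

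## 5. Proof of Theorem C

Let $H_0^1$ be the space of real, mean-zero, $2\pi$-periodic $H^1$ functions. Let $\gamma_k(V)$ be the length of the $k$th gap of $-\partial^2+V$, counting closed gaps. It is conserved by KdV, and by min–max it is $2$-Lipschitz in $\|V\|_\infty$.

We use the following facts about Birkhoff coordinates [KP]. There are real analytic maps $\zeta_k:H_0^1\to\mathbb C$, $k\geq1$, with these properties.

- The KdV flow is $\zeta_k(t)=e^{i\omega_kt}\zeta_k(0)$.
- The actions $I_k=|\zeta_k|^2/2$ are translation invariant. The map $V\mapsto I=(I_k)$ is real analytic for the norm $\|I\|=\sum k^3|I_k|$.
- $I_k=u_k\gamma_k^2$, where $u_k$ and $\gamma_k^2$ are real analytic and $u_k>0$.
- Each frequency $\omega_k$ is a real analytic function of $I$. Near $I=0$,
$$\omega_k=k^3-\kappa_0I_k+O(\|I\|^2),\qquad\kappa_0\neq0. \tag{17}$$

The next lemma shows that a temporal frequency depends on the relative phase of the two cosines, at resonances of arbitrarily high order.

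**Lemma 5.** *Let $p,r\ge1$ be integers such that $\ell=p+r$ is an odd prime. For almost every $(a,b)$, the function*
$$y\mapsto\omega_p\big(a\cos px+b\cos(rx+y)\big)$$
*is nonconstant.*

*Proof.* Suppose not. By analyticity, the function is then constant for all $(a,b)$. By translation invariance,
$$\omega_p\big(z_1e^{ipx}+\bar z_1e^{-ipx}+z_2e^{irx}+\bar z_2e^{-irx}\big)$$
is independent of the phases of $z_1,z_2$. Its Taylor series therefore involves only the products $z_1\bar z_1$ and $z_2\bar z_2$. Hence the holomorphic extension of $\omega_p$ is constant on the complex potentials
$$W_z=z(e^{ipx}+e^{-irx}),\qquad |z|\ll1.$$

Since $p$ and $r$ are coprime, translation invariance also shows that $I(z_1e^{ipx}+z_2e^{-irx})$ is a power series in $z_1^rz_2^p$ with no constant term. So $\|I(W_z)\|=O(|z|^\ell)$. By (17), we reach a contradiction once we prove
$$\gamma_p^2(W_z)=4\Sigma z^\ell+o(z^\ell)\quad(z\downarrow0),\qquad\text{with }\Sigma\ne0. \tag{18}$$

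Here $\gamma_p^2(W_z)$ is the squared difference of the two eigenvalues near $p^2/4$ of $-\partial^2+W_z$, acting on the closed span of $e^{i(m-p/2)x}$, $m\in\mathbb Z$. In this basis, $-\partial^2-p^2/4$ is diagonal with entries $m(m-p)$, and $W_z$ shifts $m$ by $+p$ or $-r$.

Take the Schur complement onto $m\in\{0,p\}$. For small $\nu$, the number $p^2/4+\nu$ is an eigenvalue exactly when
$$(\nu-A_{00})(\nu-A_{pp})=A_{0p}A_{p0}. \tag{19}$$
Each $A_{ij}$ is a convergent Neumann series. It sums over paths from $j$ to $i$, with steps $+p$ and $-r$, whose interior vertices avoid $\{0,p\}$. The weight of a path is
$$z^{\text{length}}\prod_{\text{interior }m}\big(\nu-m(m-p)\big)^{-1}.$$
Both steps are congruent to $p$ modulo $\ell$. Therefore
$$A_{00},A_{pp}=O(z^\ell),\qquad A_{p0}=z+O(z^{\ell+1}),\qquad A_{0p}=z^{\ell-1}\big(\Sigma+O(|\nu|+|z|)\big),$$
where
$$\Sigma=\sum_{\text{paths}}\ \prod_{j=1}^{\ell-2}\frac{-1}{m_j(m_j-p)}.$$
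This sum runs over paths $p=m_0,\dots,m_{\ell-1}=0$ with $r-1$ steps $+p$ and $p$ steps $-r$.

On every such path, $m_j\equiv(j+1)p\pmod\ell$. So no interior vertex is $0$ or $p$, and all $\binom{\ell-1}{p}$ orderings of the steps occur. Furthermore, every summand is the reciprocal of an integer, and these integers all have the same nonzero residue modulo $\ell$. The prime $\ell$ does not divide $\binom{\ell-1}p$. Thus $\Sigma$ is nonzero modulo $\ell$, and in particular $\Sigma\neq0$.

Finally, substitute $\nu=z^{\ell/2}\sigma$ in (19). This gives $\sigma^2=\Sigma+o(1)$, uniformly for bounded $\sigma$. By Rouché's theorem, the two eigenvalues correspond to $\sigma=\pm\sqrt\Sigma+o(1)$. This proves (18). ∎

**Proof of the theorem.** Discard a null set of $(a,b)$, so that the conclusion of Lemma 5 holds at $(p^2a,p^2b)$ for all pairs $p,r$ as in the lemma. Put
$$\kappa=\tfrac13\big(\gamma(a)-2|b|\big)>0.$$
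For $\theta\in(\mathbb R/2\pi\mathbb Z)^2$, let $F_\beta(t,\theta)$ be the value at $(t,0)$ of the solution with datum
$$a\cos(x+\theta_1)+b\cos(\beta x+\theta_2).$$
By Theorem A, $F$ is continuous in $(\beta,t,\theta)$, and that solution equals $F_\beta(t,\theta+(x,\beta x))$. Hence the sets
$$\mathcal A_m=\big\{\beta>0:\ |F_\beta(t,\theta+(0,y))-F_\beta(t,\theta)|\le\kappa\ \text{ for all } t\ge0,\ \theta,\ |y|\le1/m\big\}$$
are closed in $(0,\infty)$.

If $\beta$ is irrational and $\{q(t):t\geq0\}$ is precompact, then $\{F_\beta(t,\cdot):t\geq0\}$ is precompact in $C(\mathbb T^2)$. It is then equicontinuous, so $\beta\in\bigcup_m\mathcal A_m$. The ratios $r/p$ with $p+r$ an odd prime are dense in $(0,\infty)$. By Baire's theorem, it suffices to show that no such ratio lies in any $\mathcal A_m$.

Suppose $r/p\in\mathcal A_m$, and fix $|y|\le1/m$. Let $V_y(t)$ be the $2\pi$-periodic solution with datum
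$$V_y(0)=p^2\big(a\cos px+b\cos(rx+y)\big).$$
By scaling, $\|V_y(t)-V_0(t)\|_\infty\le p^2\kappa$ for all $t\ge0$. The $p$th gap of $p^2a\cos px$ has length $p^2\gamma(a)$, so
$$\gamma_p(V_0(t))=\gamma_p(V_0(0))\ge3p^2\kappa.$$
Therefore $\gamma_p\ge p^2\kappa$ at all the potentials
$$(1-\sigma)V_0(t)+\sigma V_y(t),\qquad t\ge0,\quad 0\le\sigma\le1.$$

By the conservation laws, these potentials are bounded in $H^2$. Their closure in $H_0^1$ is thus a compact set on which $\zeta_p\ne0$. Choose a continuous branch of $\arg\zeta_p$ in the variables $(t,\sigma)$. By compactness, its $\sigma$-derivative is uniformly bounded. Comparing $\sigma=0$ with $\sigma=1$ shows that
$$t\,\big|\omega_p(V_y(0))-\omega_p(V_0(0))\big|$$
is bounded for $t\ge0$.

Hence $\omega_p(V_y(0))$ is constant for $|y|\le1/m$, and by analyticity for all $y$. This contradicts the choice of $(a,b)$. ∎

## References

- [BDGL] I. Binder, D. Damanik, M. Goldstein, M. Lukić, *Almost periodicity in time of solutions of the KdV equation*, Duke Math. J. (2018).
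- [Bo] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II*, Geom. Funct. Anal. (1993).
- [CKV] A. Chapouto, R. Killip, M. Vişan, *Bounded solutions of KdV: uniqueness and the loss of almost periodicity*, Duke Math. J. (2024).
- [De] P. Deift, *Some open problems in random matrix theory and the theory of integrable systems*, Contemp. Math. (2008); Part II, SIGMA (2017).
- [DL] D. Damanik, D. Lenz, *Absence of absolutely continuous spectrum for generic quasi-periodic Schrödinger operators on the real line*, arXiv (2019).
- [DLVY] D. Damanik, M. Lukić, A. Volberg, P. Yuditskii, *The Deift conjecture: a program to construct a counterexample*, arXiv (2021).
- [EVY] B. Eichinger, T. VandenBoom, P. Yuditskii, *KdV hierarchy via Abelian coverings and operator identities*, Trans. Amer. Math. Soc. Ser. B (2019).
- [Ko] S. Kotani, *Construction of KdV flow: a unified approach*, Peking Math. J. (2023).
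- [KP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer (2003).
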